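\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\Wad}{W^{\mathrm{ad}}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\real}{Re}

\title{Anchoring of Archimedean spirals in media\\ with multiple inhomogeneities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spiral waves in chemical and cardiac media can be pinned by small defects. Boily, LeBlanc and Matsui proved that, for $n$ weak inhomogeneities, such anchoring occurs in wedges around the axes of parameter space. Their proof needs a spectral gap, and Archimedean spirals have none.

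We treat spectrally stable Archimedean spirals of planar reaction-diffusion systems, in every parameter direction and with no symmetry assumption on the inhomogeneities. To each direction we attach a planar vector field. Time-periodic waves can branch from the spiral only at zeros of this field. They do so at every nondegenerate zero, and they are nonlinearly stable at every hyperbolic sink. In the absence of inhomogeneities, we obtain the nonlinear stability of the spiral itself under perturbations that are small in the supremum norm.
\end{abstract}

\section{Introduction}

Spiral waves organize the dynamics of many excitable and oscillatory media, among them the Belousov--Zhabotinsky reaction and heart muscle. Such media are never uniform, and a spiral that comes near a defect may be pinned or pushed away \cite{Dav,MPP}. The pinned wave is said to be anchored.

The rigorous theory of anchoring rests on symmetry. Barkley \cite{B2} traced the motion of spirals to the Euclidean invariance of the governing equations, and Sandstede, Scheel and Wulff \cite{SSW} supported this view with a center manifold theorem. LeBlanc and Wulff \cite{LW} used it to explain anchoring at one inhomogeneity. Boily, LeBlanc and Matsui \cite[Theorem 3.6]{BLM} considered $n$ circularly symmetric inhomogeneities with amplitudes $\lambda_1,\dots,\lambda_n$. They showed that, if a coefficient $\alpha_j$ has nonzero real part, then a perturbed rotating wave exists in a wedge around the $\lambda_j$-axis, and is anchored when $\lambda_j\real\alpha_j<0$. For $n=2$ they also followed these waves out of the wedges. Later work covers anisotropic media \cite{Bo} and lattices \cite{CL,KL}.

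All of these results rely on a gap between the critical eigenvalues and the rest of the spectrum. As is pointed out in \cite{BLM}, this excludes Archimedean spirals, which emit wave trains and have essential spectrum on the imaginary axis. Their drift has been computed formally by means of response functions \cite{BH,BBBF}. Sandstede and Scheel \cite{SS} developed their linear theory and proved their robustness among homogeneous systems. The gap reappears in a norm that permits exponential growth, but the nonlinearity is not differentiable in that norm. Even the nonlinear stability of the unperturbed spiral is listed as open in \cite[\S12.3]{SS}. The analogous problem for sources on the line was solved, for localized perturbations, by Beck, Nguyen, Sandstede and Zumbrun \cite{BNSZ}.

We consider the system
\begin{equation}\label{rd}
u_t=D\Delta u+f(u)+\sum_{j=1}^n\lambda_jg_j(x,u,\lambda),\qquad x\in\R^2,\quad u\in\R^N.
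\end{equation}
Here $D$ is a positive diagonal matrix, and $f$ and the $g_j$ are smooth. For $(u,\lambda)$ in bounded sets, all derivatives of $g_j$ are bounded and
\[
|g_j(x,u,\lambda)|\le C(1+|x|)^{-p}\qquad\text{for some }p>1.
\]
We assume that for $\lambda=0$ there is a spectrally stable Archimedean spiral, in the sense of Hypotheses \ref{h1}--\ref{h3} below. To each direction $\mu\in S^{n-1}$ we attach a planar vector field $F_\mu=\sum_j\mu_jF_j$, and we prove the following.
\begin{enumerate}
\item For small $\lambda$ in the direction $\mu$, time-periodic waves branch from the spiral at every nondegenerate zero of $F_\mu$, and can do so only at zeros (Theorem \ref{exist}).
\item For $\lambda=0$ the spiral is Lyapunov stable in the supremum norm. Nearby solutions converge to one of its translates, exponentially and locally uniformly (Theorem \ref{stab0}).
\item The wave born at a hyperbolic sink of $F_\mu$ is nonlinearly stable, with a basin whose size does not shrink with $\lambda$. It is unstable if $F_\mu'$ has an eigenvalue of positive real part (Theorem \ref{anchor}).
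\end{enumerate}
The wedge theorem of \cite{BLM}, now for Archimedean spirals, is the case in which $\mu$ lies on an axis (Corollary \ref{wedge}).

The proof alternates between two norms, as in the study of convectively unstable fronts \cite{GS}. Smallness in the supremum norm gives control in the weighted norm. The main work is the converse, which requires following the phase of the far field for all time. We use the modulation ansatz of \cite{DSSS}. As de Rijk and van Winden \cite{dRvW} do for planar fronts, we let the phase solve a viscous Hamilton--Jacobi equation whose forcing is chosen to absorb the slowly decaying part of the error. In \cite{dR,dRvW} the critical quadratic term is removed by the Cole--Hopf transform. That transform does not linearize our anisotropic phase equation, but it still produces subsolutions. We also apply the forcing only at widely spaced times, which makes the coupling between phase and error small.

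Section 2 contains the hypotheses, the linear estimates and the definition of $F_\mu$. In Section 3 we analyze the far field. The main results are stated and proved in Section 4, and Section 5 gives examples.

\section{Reduction to the Drift Field}

We identify $\R^2$ with $\mathbb C$ and write $x=re^{\ii\varphi}$. We may assume that $p<3/2$. All our solutions stay near the range of the spiral, so after a cutoff we may take the bounds on $f$, the $g_j$ and their derivatives to be global in $u$.

\subsection{The wave trains}

\begin{hyp}\label{h1}
For $\lambda=0$, system \eqref{rd} has a solution $W(\omega t-kx_1)$, where $\omega>0$, $k\ne0$ and $W$ has minimal period $2\pi$. The operators
\[
\cL(\zeta)=D(\ii\zeta_1-k\partial_\sigma)^2-\zeta_2^2D-\omega\partial_\sigma+f'(W(\sigma))
\]
on $L^2(S^1)$ have their spectrum in the open left half-plane for all $\zeta\in\R^2\setminus(k\mathbb Z\times\{0\})$. So does $\cL_0=\cL(0)$, apart from an algebraically simple eigenvalue $0$. This eigenvalue continues as
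\[
\Lambda(\zeta)=-\ii c\zeta_1-d_1\zeta_1^2-d_2\zeta_2^2+O(|\zeta|^3),\qquad c,d_1,d_2>0.
\]
\end{hyp}

Let $\Wad$ span the kernel of $\cL_0^*$, with $\Wad\cdot W'$ of mean one. By the implicit function theorem, $W$ belongs to a smooth family $W(\sigma;\hat k)$ of wave trains with frequency $\varpi(\hat k)$. Differentiation in $\hat k$ gives $\cL_0W_k=\varpi'W'-2kDW''$. Expanding the eigenfunction of $\cL(\zeta)$ as $W'-\ii\zeta_1W_k-\zeta_1^2Y_1-\zeta_2^2Y_2+\cdots$, we find that $c=\varpi'(k)$ and
\begin{equation}\label{Y}
\cL_0Y_1=d_1W'+cW_k-DW'-2kDW_k',\qquad \cL_0Y_2=d_2W'-DW'.
\end{equation}
Put $\kappa=kd_2/c$. Since $c\neq0$, each $\nu$ near $\omega$ is the frequency of a unique wave number $k_\nu$ near $k$. All the quantities just introduced depend smoothly on $\nu$.

Let $\Phi=\omega t-kx_1+\mathrm{const}$, and let $U_\infty(t,s)$ be the evolution operator of $w_t=D\Delta w+f'(W(\Phi))w$. Let $S_\infty$ be the semigroup generated by $-c\partial_1+d_1\partial_1^2+d_2\partial_2^2$.

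\begin{lemma}\label{plane}
There is a constant $C$ such that, for $T=t-s\ge0$,
\begin{enumerate}
\item[(a)] $\|U_\infty(t,s)w\|_\infty\le C\|w\|_\infty$;
\item[(b)] $\big\|U_\infty(t,s)w-W'(\Phi(t))\,S_\infty(T)[\Wad(\Phi(s))\cdot w]\big\|_\infty\le CT^{-1/2}\|w\|_\infty$;
\item[(c)] $\|e^{-\eta x_1}U_\infty(t,s)w\|_\infty\le C_\eta e^{-c\eta T/2}\|e^{-\eta x_1}w\|_\infty$ for each small $\eta>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds are elementary for $T\le1$, so let $T\ge1$. Let $G_\zeta(\sigma,\sigma')$ be the kernel of $e^{T\cL(\zeta)}$ with respect to $d\sigma'/2\pi$. Take $\chi\in C_c^\infty(-|k|,|k|)$, equal to $1$ near $0$, whose translates by $k\mathbb Z$ sum to $1$. By the Bloch decomposition, $U_\infty(t,s)$ has the kernel
\[
\frac1{4\pi^2}\int_{\R^2}e^{\ii\zeta\cdot(x-y)}\chi(\zeta_1)\,G_\zeta\big(\Phi(x,t),\Phi(y,s)\big)\,d\zeta .
\]
The kernel $G_\zeta$ is analytic in $\zeta$, and parabolic smoothing turns $L^2$ bounds for the semigroup into uniform bounds for $G_\zeta$. We use Hypothesis \ref{h1} on compact sets and an energy estimate for large $|\zeta_2|$. In a complex neighborhood of $\operatorname{supp}\chi\times\R$ of fixed width, this gives
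\[
G_\zeta=e^{T\Lambda(\zeta)}\Pi_\zeta+O(e^{-\theta T})\ \text{ near }\zeta=0,\qquad G_\zeta=O\big(e^{-\theta T(1+|\zeta_2|^2)}\big)\ \text{ elsewhere},
\]
where $\theta>0$, $\Pi_\zeta$ is analytic and $\Pi_0=W'(\sigma)\Wad(\sigma')^\top$. Now regard
\[
e^{\ii cT\zeta_1}\chi(\zeta_1)G_\zeta-e^{-T(d_1\zeta_1^2+d_2\zeta_2^2)}\Pi_0
\]
as a function of $\sqrt T\zeta$. Its derivatives of order at most three have $L^1$ norm $O(T^{-1/2})$, uniformly in $\sigma,\sigma'$. The operator in (b) therefore has a kernel bounded by
\[
CT^{-3/2}\big(1+T^{-1/2}|x-y-cTe_1|\big)^{-3}.
\]
This proves (b), and (a) follows.

Conjugation by $e^{\eta x_1}$ replaces $G_\zeta$ by $G_{\zeta-\ii\eta e_1}$. For small $\eta$ and small real $\zeta$ we have $\real\Lambda(\zeta-\ii\eta e_1)\le-3c\eta/4$. The derivatives of the new symbol up to order three thus have $L^1$ norm $O(T^3e^{-3c\eta T/4})$, which gives (c).
\end{proof}

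\subsection{The spiral}

We use the rescaled time $\tau=\nu t$, and set
\[
V_\nu(x,\tau)=W(\tau+\varphi-k_\nu r-\kappa_\nu\log r;\,k_\nu).
\]

\begin{hyp}\label{h2}
For $\lambda=0$, system \eqref{rd} has a bounded solution $u_*(x,\omega t)$ such that $u_*(x,\tau)=u_*(e^{\ii\tau}x,0)$ and $u_*-V_\omega\to0$ uniformly as $r\to\infty$.
\end{hyp}

This is the far-field shape derived in \cite{SS}. Let $\cB$ be the space of measurable functions with finite norm $\|w\|_\eta=\|e^{-\eta|x|}w\|_\infty$. Let $U_*$ be the evolution operator of $\omega w_\tau=D\Delta w+f'(u_*)w$, and put $M=U_*(2\pi,0)$. The map
\[
\cT:\R\times\R^2\to\cB,\qquad \cT(s,y)=(s\,\partial_\tau u_*-y\cdot\nabla u_*)\big|_{\tau=0},
\]
takes values in $\ker(M-I)$. It is injective, because $\cT(s,y)=(s-k\,y\cdot x/r)W'+o(1)$ as $r\to\infty$.

\begin{hyp}\label{h3}
For all small $\eta>0$, the only eigenvalue of $M$ on $\cB$ of modulus at least $1$ is $1$, and it has algebraic multiplicity three.
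\end{hyp}

In the co-rotating frame, these three modes are the symmetry eigenvalues $0,\pm\ii\omega$. We fix an $\eta$ for which Hypothesis \ref{h3} and Lemma \ref{plane}(c) hold.

A change of frequency changes the emitted wave number, so the perturbed waves will not be uniformly close to $u_*$. We compare them instead with
\[
\bar u_\nu=u_*+\chi_0(r)(V_\nu-V_\omega),
\]
where the smooth cutoff $\chi_0$ is $0$ for $r\le1$ and $1$ for $r\ge2$. The function $\bar u_\nu$ and its derivatives are bounded, and they depend smoothly on $\nu$ in the norm $\|\cdot\|_\eta$. Moreover $\bar u_\nu-V_\nu\to0$ as $r\to\infty$, uniformly in $\nu$.

Call the equation $\nu w_\tau=D\Delta w+B(x,\tau)w$ \emph{$\delta$-admissible} if $|\nu-\omega|\le\delta$ and $|B-f'(\bar u_\nu)|\le\delta$ everywhere. We denote its evolution operator by $U$. We write $\one_{\le R}$ and $\one_{>R}$ for multiplication by the indicators of $\{r\le R\}$ and $\{r>R\}$. Operator norms in this section are taken on $\cB$.

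\begin{lemma}\label{weighted}
\begin{enumerate}
\item[(a)] As $J\to\infty$, $M^J$ converges in norm to $\cT\ell$, where $\ell:\cB\to\R^3$ satisfies $\ell\cT=I$ and $\ell M=\ell$. Moreover $\|\ell\one_{>R}\|\to0$ as $R\to\infty$.
\item[(b)] There are $J\in\mathbb N$ and $\delta_0>0$ such that $\|U(2\pi J,0)-\cT\ell\|\le1/4$ for all $\delta_0$-admissible equations.
\item[(c)] For fixed $j$, $\|\ell U(2\pi j,\tau)-\ell U_*(2\pi j,\tau)\|\to0$ as $\delta\to0$, uniformly over $\tau\in[0,2\pi j]$ and over $\delta$-admissible equations.
\end{enumerate}
\end{lemma}

\begin{proof}
On bounded time intervals, the operators $U$ are uniformly bounded in each of the norms $\|\cdot\|_\infty$, $\|\cdot\|_\eta$ and $\|\cdot\|_{2\eta}$. The last bound gives
\begin{equation}\label{off}
\|\one_{\le R/2}U\one_{>R}\|\le Ce^{-\eta R/2}.
\end{equation}
Let $U_i$ come from $\delta_i$-admissible equations with $\delta_i\to0$. The coefficients converge locally uniformly to those of $U_*$. By Duhamel's formula,
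\begin{equation}\label{near}
\|(U_i-U_*)\one_{\le R}\|\to0
\end{equation}
for fixed $R$, uniformly on bounded time intervals. We claim that, if $R_i\to\infty$, then
\begin{equation}\label{far}
\limsup_i\|U_i(2\pi J,0)\one_{>R_i}\|\le Ce^{-\pi c\eta J/\omega},
\end{equation}
with $C$ independent of $J$. Take solutions $w_i$ whose data have norm at most $1$ and are supported in $r>R_i$, and evaluate them at points $x_i$. By \eqref{off} only the case $|x_i|\to\infty$ matters, and we may assume that $x_i/|x_i|\to e$. A subsequence of $e^{-\eta|x_i|}w_i(x_i+\cdot,\tau)$ converges, locally weak-$*$ at $\tau=0$ and locally uniformly for $\tau>0$. The limit solves the linearization about a plane wave train with direction $e$. It is $O(e^{\eta e\cdot x})$, and it is at most $e^{\eta e\cdot x}$ initially. Lemma \ref{plane}(c) now gives \eqref{far}.

The operator $M^J\one_{\le R}$ is compact. By \eqref{far} with $U_i=U_*$, the essential spectral radius of $M$ is less than $1$. Hypothesis \ref{h3} then shows that $M^J$ converges to a projection onto the range of $\cT$. Using \eqref{far} again we get $\|\cT\ell\one_{>R}\|\to0$, which proves (a).

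For (b), let $R_i\to\infty$ so slowly that \eqref{near} holds with $R=R_i$. Then \eqref{far} and (a) give
\[
\limsup_i\|U_i(2\pi J,0)-\cT\ell\|\le\|M^J-\cT\ell\|+Ce^{-\pi c\eta J/\omega},
\]
which is less than $1/4$ for large $J$. Finally, \eqref{off} and (a) show that $\|\ell U\one_{>R}\|\to0$ uniformly in $U$. Together with \eqref{near}, this proves (c).
\end{proof}

\subsection{The drift field}

Let $\ell_\tau=\ell U_*(2\pi,\tau)$, extended periodically in $\tau$. These are the response functions of \cite{BH,BBBF}. For a continuous $2\pi$-periodic function $h$ with values in $\cB$, put
\[
\langle h\rangle=\frac1{2\pi}\int_0^{2\pi}\ell_\tau h(\tau)\,d\tau\in\R\times\R^2 .
\]
Then $\langle s\,\partial_\tau u_*-y\cdot\nabla u_*\rangle=(s,y)$. Since $I-M$ is invertible on $\ker\ell$,
\begin{equation}\label{fred}
\omega w_\tau-D\Delta w-f'(u_*)w=h\ \text{ has a periodic solution in }\cB\iff\langle h\rangle=0 .
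\end{equation}
We define the frequency shifts $\Omega_j$ and the \emph{drift fields} $F_j$ by
\[
\big(\Omega_j(z),F_j(z)\big)=\big\langle g_j(\cdot+z,u_*,0)\big\rangle,\qquad z\in\R^2 .
\]
They are smooth functions of $z$. For $\mu\in S^{n-1}$ we set $\Omega_\mu=\sum_j\mu_j\Omega_j$ and $F_\mu=\sum_j\mu_jF_j$.

\section{Analysis of the Far Field}

The aim of this section is Proposition \ref{confine}: a solution that starts uniformly close to $\bar u_\nu$, and stays close in the weighted norm, stays uniformly close. We use the original time $t$. The symbols $k,W,\Wad,c,d_j,\kappa,Y_j$ refer to the wave train of frequency $\nu$, with $\nu$ near $\omega$.

The proof involves large parameters $T\ll\rho_0\le R$ and a small parameter $a$. Constants denoted by $C$ are independent of these parameters, of $\nu$ and of time. Constants denoted by $C_T$ may depend on $T$.

\subsection{The phase equation}

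To avoid a boundary, we replace the core by a second end. Fix a smooth function $m_0\ge1/2$ with $m_0(s)=|s|$ for $|s|\ge1$, and let $m(r)=Rm_0(r/R)$. Then $m$ is comparable to $R+|r|$, and $|m^{(j)}|\le C_jm^{1-j}$. We work on the cylinder $\R\times S^1$ with the metric $dr^2+m^2d\varphi^2$, which is the Euclidean metric for $r\ge R$. Put
\[
X_1=\partial_r,\qquad X_2=m^{-1}\partial_\varphi,\qquad \mathfrak c=m'/m,\qquad \Delta=X_1^2+X_2^2+\mathfrak cX_1 .
\]
We write $X=(X_1,X_2)$, and $|X^j\psi|$ for the largest modulus of a product of $j$ of these fields applied to $\psi$.

The phase equation is
\begin{equation}\label{HJ}
\cP\psi=Q(X\psi),\qquad \cP=\partial_t+cX_1-d_1X_1^2-d_2X_2^2,\qquad Q(q)=\frac{\varpi''}2q_1^2+\frac c{2k}q_2^2 .
\end{equation}
Given $\psi$, we define
\[
\Phi^0=\nu t+\varphi-kr-\kappa\log m,\qquad \Phi=\Phi^0+\psi,\qquad \hat k=\operatorname{sgn}(k)\,|X\Phi|,
\]
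\[
b_1=X_1^2\psi,\qquad b_2=X_2^2\psi-k\mathfrak c,\qquad A[\psi]=W(\Phi;\hat k)+b_1Y_1(\Phi)+b_2Y_2(\Phi).
\]
Note that $A[0]=V_\nu+O(1/R)$ for $r\ge R$.

\begin{lemma}\label{residual}
Suppose that $\psi$ solves \eqref{HJ}, and that $1/R$ and $|X^j\psi|$, $1\le j\le4$, are small. Then $A=A[\psi]$ has the residual $E[\psi]=A_t-D\Delta A-f(A)$ with
\[
|E[\psi]|\le C\Big(|X^3\psi|+|X^4\psi|+|X\psi|^3+\big(|X\psi|+|X^2\psi|+m^{-1}\big)\big(|X^2\psi|+m^{-1}\big)\Big).
\]
\end{lemma}

\begin{proof}
Write $\equiv$ for equality up to terms bounded by the right-hand side. We have $X\Phi=-ke_1+P$, where $P=(X_1\psi-\kappa\mathfrak c,\ X_2\psi+m^{-1})$. Hence
\[
\hat k=k-P_1+P_2^2/(2k)+O(|P|^3).
\]
Together with \eqref{HJ}, this gives
\[
\hat k_t\equiv cb_1,\qquad X\Phi\cdot X\hat k\equiv kb_1,\qquad \Delta\Phi\equiv b_1+b_2,\qquad \Delta\hat k\equiv|X\hat k|^2\equiv0 .
\]
Since $c\kappa=kd_2$, we also have
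\[
\Phi_t-\varpi(\hat k)\equiv\psi_t+cX_1\psi-c\kappa\mathfrak c-Q(X\psi)=d_1b_1+d_2b_2 .
\]
By the wave train equation, the residual of $W(\Phi;\hat k)$ is exactly
\[
(\Phi_t-\varpi(\hat k))W'+\hat k_tW_k-D\big(W'\Delta\Phi+2W_k'\,X\Phi\cdot X\hat k+W_k\Delta\hat k+W_{kk}|X\hat k|^2\big),
\]
with $W$ evaluated at $(\Phi;\hat k)$. By \eqref{Y}, this is $\equiv b_1\cL_0Y_1+b_2\cL_0Y_2$. The quantities $\partial_tb_j$, $Xb_j$, $\Delta b_j$ and $b_j^2$ are all $\equiv0$. Adding $b_jY_j(\Phi)$ therefore changes the residual by a term $\equiv-b_j\cL_0Y_j$, and the two contributions cancel.
\end{proof}

\subsection{Estimates for the phase}

Let $S(t)$ be the solution semigroup of $\cP\psi=0$. It preserves positivity. On functions of $r$ alone it is convolution with $\Gamma_t(\cdot-ct)$, where $\Gamma_t$ is the Gaussian of variance $2d_1t$. Put
\[
t_i=iT,\qquad \rho(r,t)=\rho_0+\min\big(\max(t,0),|r-R|\big).
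\]
Since $\rho_0\le R$, we have $\rho\le Cm$.

\begin{lemma}\label{phase}
Let $T\ge2$, let $\rho_0$ be large depending on $T$, and let $aT^{3/2}$ be small. Suppose that $|\phi_i|\le a\rho(\cdot,t_i)^{-p}$ for $0\le i\le I$. Let $\psi$ vanish for $t<t_1$, solve \eqref{HJ} between the times $t_i$, and jump by $S(T)\phi_i$ at time $t_{i+1}$. Then $\psi$ exists for $t\le t_{I+1}$, and
\begin{equation}\label{psi}
|\psi|+\rho^{1/2}|X\psi|+\rho|X^2\psi|\le Ca,\qquad |X^3\psi|+|X^4\psi|\le CaT^{-3/2}\rho^{-p}.
\end{equation}
The jumps satisfy
\begin{equation}\label{jump}
|X^jS(T)\phi_i|\le CaT^{-j/2}\rho(\cdot,t_{i+1})^{-p},\qquad 0\le j\le4 .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: two linear estimates.} First, for any $t$,
\begin{equation}\label{sum}
\sum_{i:\ t_i\le t-1}S(t-t_i)\,\rho(\cdot,t_i)^{-p}\le C .
\end{equation}
Indeed, $\rho^{-p}\le(1+t_i)^{-p}+(1+|r-R|)^{-p}$. The first term is summable in $i$, and the second is integrable in $r$. For each $\xi$, the function $s\mapsto\Gamma_s(\xi-cs)$ is unimodal, has integral at most $1/c$, and is bounded for $s\ge1$. Its sum over the values $s=t-t_i\ge1$ is therefore bounded uniformly in $\xi$, and \eqref{sum} follows.

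Next, fix a point $(r_*,\varphi_*,t_*)$, and let $\rho_*$ and $m_*$ be the values of $\rho$ and $m$ there. Both functions are uniformly Lipschitz, and $\rho\le Cm$. So there is a fixed $\theta\in(0,1)$ such that they vary by a factor of at most $2$ on the set $|r-r_*|+|t-t_*|\le(4+2c)\theta\rho_*$. For $1\le L^2\le\theta\rho_*$, let
\[
\mathcal C_L=\big\{|r-r_*-c(t-t_*)|<L,\quad m_*|\varphi-\varphi_*|<L,\quad t_*-L^2<t\le t_*\big\}.
\]
Rescale $\mathcal C_L$ to unit size in the frame moving with speed $c$. Then $L^2\cP$ becomes $\partial_t-d_1\partial_1^2-d_2(m_*/m)^2\partial_2^2$, which is uniformly parabolic with uniformly smooth coefficients. The interior $W^{2,1}_q$ estimates \cite{Lie}, applied to spatial derivatives, give for $1\le j\le4$
\begin{equation}\label{interior}
|X^j\psi(r_*,\varphi_*,t_*)|\le CL^{-j}\Big(\sup_{\mathcal C_L}|\psi|+\sum_{l<j}L^{l+2}\sup_{\mathcal C_L}|X^l\cP\psi|\Big).
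\end{equation}
We take $\rho_0$ so large that $\theta\rho_0\ge T$ and $\rho_0^{p-3/2}\le T^{-3/2}$.

\emph{Step 2: the linear part.} Let $\psi_i(t)=S(t-t_i)\phi_i$ and $\psi^{\rm lin}(t)=\sum_{t_{i+1}\le t}\psi_i(t)$. By \eqref{sum}, $|\psi^{\rm lin}|\le Ca$. At the chosen point, each term has an age $s=t_*-t_i\ge T$.

Suppose that $s\le\theta\rho_*$, and take $L^2=s/2$. Then $|\psi_i|\le Ca\rho_*^{-p}$ on $\mathcal C_L$, because the relevant Gaussian gives mass at most $Ce^{-\rho_*/C}$ to the set where $\rho(\cdot,t_i)<\rho_*/4$. By \eqref{interior},
\[
|X^j\psi_i|\le Cas^{-j/2}\rho_*^{-p}.
\]
The case $s=T$ is \eqref{jump}. The sum of $s^{-j/2}$ over these terms is $O(\rho_*^{1/2})$ for $j=1$, $O(\log\rho_*)$ for $j=2$, and $O(T^{-3/2})$ for $j=3,4$.

The terms with $s>\theta\rho_*$ add up to a solution of the homogeneous equation on $\mathcal C_L$, where now $L^2=\theta\rho_*/2$. This solution is bounded by $Ca$, by \eqref{sum}, so its $j$th derivatives at the chosen point are at most $Ca\rho_*^{-j/2}$. Since $\rho_*^{-3/2}\le T^{-3/2}\rho_*^{-p}$, we conclude that $\psi^{\rm lin}$ satisfies \eqref{psi}.

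\emph{Step 3: the size of $\psi$.} Choose $K$ with $|Q(q)|\le K(d_1q_1^2+d_2q_2^2)$. Between jumps, $\cP e^{\pm K\psi}\le0$. As long as $|\psi|\le1$, the jump of $e^{\pm K\psi}$ at $t_{i+1}$ is at most $CS(T)|\phi_i|$. The comparison principle and \eqref{sum} give $e^{\pm K\psi}\le1+Ca$. Hence $|\psi|\le Ca$ for as long as $\psi$ exists.

\emph{Step 4: the nonlinear part.} The function $\psi^{\rm nl}=\psi-\psi^{\rm lin}$ has no jumps, is bounded by $Ca$, and solves $\cP\psi^{\rm nl}=Q(X\psi)$. Let $\mathcal N$ be the supremum, up to a given time, of
\[
\rho^{1/2}|X\psi|+\rho|X^2\psi|+\rho^p\big(|X^3\psi|+|X^4\psi|\big).
\]
For $l=0,1,2,3$, the quantity $|X^lQ(X\psi)|$ is at most $C\mathcal N^2$ times $\rho^{-1}$, $\rho^{-3/2}$, $\rho^{-p-1/2}$, $\rho^{-p-1/2}$ respectively. Using \eqref{interior} with $L^2=\theta\rho_*$, we obtain
\[
\rho^{1/2}|X\psi^{\rm nl}|+\rho|X^2\psi^{\rm nl}|\le C(a+\mathcal N^2),\qquad |X^3\psi^{\rm nl}|+|X^4\psi^{\rm nl}|\le C\big(a\rho^{-3/2}+\mathcal N^2\rho^{-p}\big).
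\]
Thus $\mathcal N\le Ca+C\mathcal N^2$. Now $\mathcal N$ starts from zero, and it is continuous apart from jumps of size at most $Ca$. So $\mathcal N\le Ca$, which also rules out blow-up. Since $a^2\le aT^{-3/2}$, the last display and Step 2 give \eqref{psi}.
\end{proof}

\subsection{Confinement of the far field}

On the time step $[t_i,t_{i+1}]$ we use the norm $|v|_i=\sup\rho(\cdot,t_i)^p|v|$. If $\rho_0\ge T$, consecutive norms differ by a factor of at most $2^p$.

\begin{lemma}\label{freeze}
There is a constant $C$ with the following property. For each $T\ge2$ there is $\delta_T>0$ such that, if
\[
|\nu-\omega|+\rho_0^{-1}+\sup|B-f'(W(\Phi^0))|\le\delta_T,
\]
then the evolution operator $U$ of $v_t=D\Delta v+Bv$ on the cylinder satisfies $|U(t,s)v|_i\le C|v|_i$ for $t_i\le s\le t\le t_{i+1}$, and
\[
\big|U(t_{i+1},t_i)v-W'(\Phi^0(t_{i+1}))\,S(T)[\Wad(\Phi^0(t_i))\cdot v]\big|_i\le CT^{-1/2}|v|_i .
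\]
\end{lemma}

\begin{proof}
The weight $\rho(\cdot,t_i)^{-p}$ is comparable to a smooth function of $r$ whose first two derivatives are bounded by a multiple of the function. The scalar comparison principle and Gronwall's inequality then give $|U(t,s)v|_i\le Ce^{C(t-s)}|v|_i$, and likewise for $S$. This settles the case $t-s\le1$.

Suppose that one of the assertions fails, for fixed $T$, along a sequence with $\delta_T\to0$ and $|v|_i=1$. Choose points $(r_*,\varphi_*)$ at which it fails. Multiply $v$ by $\rho(r_*,t_i)^p$, shift time by $t_i$, and use the coordinates $(r-r_*,\,m(r_*)(\varphi-\varphi_*))$. Since $R\ge\rho_0\to\infty$, along a subsequence the following limits hold locally uniformly: the metric becomes flat, $\rho(\cdot,t_i)/\rho(r_*,t_i)\to1$, and $\Phi^0$ converges modulo $2\pi$ to the phase of the plane wave train of Hypothesis \ref{h1}. The data converge locally weak-$*$ to a function bounded by $1$. After the initial time, the solutions converge locally uniformly to bounded solutions of the planar equations. If $C$ is large enough, this contradicts Lemma \ref{plane}(a) or (b).
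\end{proof}

\begin{prop}\label{confine}
For all $r_0,\delta_1>0$ there is $\delta_2>0$ with the following property. Let $|\nu-\omega|\le\delta_2$. Let $u$ be a bounded function on $\R^2\times[0,\tau^*]$ which, in the region $r>r_0$, is a continuous solution of
\[
\nu u_\tau=D\Delta u+f(u)+h,\qquad |h|\le\delta_2(1+r)^{-p}.
\]
If $\|u(0)-\bar u_\nu(0)\|_\infty\le\delta_2$ and $\|u-\bar u_\nu\|_\eta\le\delta_2$ on $[0,\tau^*]$, then $\|u-\bar u_\nu\|_\infty\le\delta_1$ on $[0,\tau^*]$. The constant $\delta_2$ does not depend on $\tau^*$.
\end{prop}

\begin{proof}
We choose $T$, $\rho_0$, $a$, $R>r_0$ and $\delta_2$, in this order. Take a cutoff $\chi(r)$ that is $0$ for $r\le R+1$ and $1$ for $r\ge R+2$. On the cylinder, set $\tilde u=A[0]+\chi(u-A[0])$. Then
\[
\tilde u_t=D\Delta\tilde u+f(\tilde u)+\tilde h,
\]
where $\tilde h$ is the sum of $\chi h$, $(1-\chi)E[0]$ and terms supported in $R+1\le r\le R+2$. These last terms are bounded by $C(|u-A[0]|+|X(u-A[0])|)$. Let
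\[
\delta'=\delta_2e^{\eta(R+3)}+\sup_{r\ge R}|\bar u_\nu-A[0]|+R^{-2}.
\]
We have $|u-A[0]|\le\delta'$ for $R\le r\le R+3$, and also for all $r\ge R$ at $t=0$. By interior estimates, the last terms in $\tilde h$ are $O(\delta'(1+t^{-1/2}))$. Furthermore $|\chi h|_i\le\delta_2\rho_0^p$ and $|E[0]|_i\le CR^{p-2}$. Given $T,\rho_0,a$, we can therefore take $R$ large and then $\delta_2$ small so that
\begin{equation}\label{data}
|\tilde u(0)-A[0](0)|_0\le a,\qquad \int_{t_i}^{t_{i+1}}|\tilde h|_i\,dt\le aT^{-1/2},\qquad R^{p-3/2}\le aT^{-3/2}.
\end{equation}

We now construct the phase. Put $v=\tilde u-A[\psi]$, and let $v_i$ be the value of $v$ at time $t_i$, after the jump of $\psi$. Define $\psi$ recursively as in Lemma \ref{phase}, with
\[
\phi_i=\Wad(\Phi^0(t_i))\cdot v_i .
\]
We claim that $|v_i|_i\le a$ for all $i$. For $i=0$ this is part of \eqref{data}.

Assume the claim up to index $i$. Then Lemma \ref{phase} applies up to time $t_{i+1}$, with $Ca$ in place of $a$. On $(t_i,t_{i+1})$,
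\[
v_t=D\Delta v+Bv+\tilde h-E[\psi],\qquad B=\int_0^1f'(A[\psi]+sv)\,ds .
\]
Lemma \ref{residual}, \eqref{psi}, \eqref{data} and the inequality $\rho\le Cm$ give
\[
|E[\psi]|_i\le C\big(aT^{-3/2}+a^2+R^{p-3/2}\big)\le CaT^{-3/2}.
\]
By Gronwall's inequality, $|v|_i\le C_Ta$ throughout the step. Hence $|B-f'(W(\Phi^0))|\le C_Ta$, and Lemma \ref{freeze} applies if $a$ is small. Write $\varsigma=S(T)\phi_i$ for the next jump. Duhamel's formula shows that, just before $t_{i+1}$,
\[
|v-W'(\Phi^0)\varsigma|_i\le CaT^{-1/2}+C\int_{t_i}^{t_{i+1}}|\tilde h-E[\psi]|_i\,dt\le CaT^{-1/2}.
\]
On the other hand, the definition of $A$ and \eqref{jump} give
\[
\big|A[\psi+\varsigma]-A[\psi]-W'(\Phi^0)\varsigma\big|\le C\big((a+R^{-1})|\varsigma|+|X\varsigma|+|X^2\varsigma|\big)\le CaT^{-1/2}\rho^{-p}.
\]
The jump thus removes the leading part of $v$, and $|v_{i+1}|_{i+1}\le CaT^{-1/2}$. This constant $C$ does not depend on $T$. We fix $T$ so that $CT^{-1/2}\le1$, and the claim follows.

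It follows that $|\tilde u-A[0]|\le C_Ta$ at all times, including a final incomplete step. So $|u-\bar u_\nu|\le C_Ta+\delta'$ for $r\ge R+2$, while $|u-\bar u_\nu|\le\delta'$ for $r\le R+2$. It remains to take $a$ and $\delta'$ small compared with $\delta_1$.
\end{proof}

\section{Characterization of Spiral Anchoring}

Fix $\mu\in S^{n-1}$. By a \emph{wedge around $\mu$} we mean a set
\[
\big\{\lambda\in\R^n:\ 0<|\lambda|<\eps_0,\ \big|\lambda/|\lambda|-\mu\big|<\eps_0\big\}.
\]
We say that $\lambda\to0$ \emph{along} $\mu$ if $\lambda\to0$ and $\lambda/|\lambda|\to\mu$. Write $\eps=|\lambda|$ and $\eps g=\sum_j\lambda_jg_j$. The function $u(x-z,\nu t)$ solves \eqref{rd} if and only if
\begin{equation}\label{rd2}
\nu u_\tau=D\Delta u+f(u)+\eps g(x+z,u,\lambda).
\end{equation}
Following the terminology of \cite{BLM}, we call a bounded $2\pi$-periodic solution of \eqref{rd2} a \emph{perturbed rotating wave}, with center $z$ and frequency $\nu$. For $q=(s,y)$, put $u^q(x,\tau)=u(x-y,\tau+s)$.

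Perturbed rotating waves in a bounded set have uniformly bounded derivatives. Hence, as $q$, $\eps$, $\nu-\omega$ and $\sup_\tau\|u-\bar u_\nu\|_\infty$ tend to zero, interpolation gives
\begin{equation}\label{chart}
\partial_qu^q(\cdot,0)=\cT+o(1)\quad\text{in }\cB .
\end{equation}

\subsection{Existence of perturbed rotating waves}

By Lemma \ref{weighted}(a), there is a linear map $\mathcal K:\R^3\to C_c^\infty(\R^2)$ with $\ell\mathcal K=I$: cut off $\cT$ far away and renormalize. Choose $r_0$ so that its range is supported in $r\le r_0$. We call a solution \emph{pinned} if, at each time $\tau\in2\pi\mathbb N$, its deviation $w$ is replaced by $(I-\mathcal K\ell)w$. This modifies the core only.

\begin{lemma}\label{pin}
There are $\delta,\gamma,C>0$ with the following property. Let $w$ be a pinned solution of $\nu w_\tau=D\Delta w+Bw+h$, whose homogeneous part is $\delta$-admissible, and let $\ell w(0)=0$. Then
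\[
\|w(\tau)\|_\eta\le C\Big(e^{-\gamma\tau}\|w(0)\|_\eta+\sup_{[0,\tau]}\|h\|_\eta\Big).
\]
\end{lemma}

\begin{proof}
First let $h=0$. Since $\ell M=\ell$, Lemma \ref{weighted}(c) shows that each of the first $J$ corrections has norm $o(1)\|w(0)\|_\eta$ as $\delta\to0$. By Lemma \ref{weighted}(b), $\|w(2\pi J)\|_\eta\le\frac12\|w(0)\|_\eta$ for small $\delta$. A forcing term adds at most $C\sup\|h\|_\eta$. Now iterate.
\end{proof}

\begin{thm}\label{exist}
Assume Hypotheses \ref{h1}--\ref{h3}.
\begin{enumerate}
\item[(a)] Let $\cO\subset\R^2$ be a bounded open set such that $F_\mu\ne0$ on $\partial\cO$ and $\deg(F_\mu,\cO,0)\ne0$. For every $\lambda$ in some wedge around $\mu$, there is a perturbed rotating wave $u_\lambda$ with center $z_\lambda\in\cO$ and frequency $\nu_\lambda$. As $\lambda\to0$ along $\mu$,
\[
F_\mu(z_\lambda)\to0,\qquad \nu_\lambda=\omega+|\lambda|\,\Omega_\mu(z_\lambda)+o(|\lambda|),
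\]
\[
\sup_\tau\|u_\lambda-\bar u_{\nu_\lambda}\|_\infty\to0,\qquad \sup_\tau\|u_\lambda-u_*\|_\eta=O(|\lambda|).
\]
\item[(b)] Conversely, consider a sequence of perturbed rotating waves $u$ for which $\lambda\to0$ along $\mu$, $\nu\to\omega$, $z\to z_0$ and $\sup_\tau\|u-\bar u_\nu\|_\infty\to0$. Then $F_\mu(z_0)=0$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $z$ lie in a bounded set, and suppose that $\hat\eps=\eps+|\nu-\omega|$ is small. In terms of $w=u-\bar u_\nu$, equation \eqref{rd2} reads
\begin{equation}\label{weq}
\nu w_\tau=D\Delta w+Bw+\eps g(x+z,u,\lambda)-\mathcal R_\nu,\qquad B=\int_0^1f'(\bar u_\nu+sw)\,ds,
\end{equation}
where $\mathcal R_\nu=\nu\partial_\tau\bar u_\nu-D\Delta\bar u_\nu-f(\bar u_\nu)$. In $\cB$ we have
\[
\mathcal R_\nu=(\nu-\omega)\Big[\partial_\tau u_*+\big(\omega\partial_\tau-D\Delta-f'(u_*)\big)\partial_\nu\bar u_\nu\big|_{\nu=\omega}\Big]+O(|\nu-\omega|^2).
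\]
By \eqref{fred}, it follows that $\langle\mathcal R_\nu\rangle=(\nu-\omega,0)+O(|\nu-\omega|^2)$.

\emph{Step 1: the pinned solution stays small.} Let $w$ be the pinned solution of \eqref{weq} with $w(0)=0$, and let $\delta_1$ be small. As long as $\|w\|_\infty\le\delta_1$, Lemma \ref{pin} gives $\|w\|_\eta\le C\hat\eps$. For small $\hat\eps$, Proposition \ref{confine} improves the first bound to $\|w\|_\infty\le\delta_1/2$. The norm $\|w\|_\infty$ is continuous apart from jumps of size $O(\hat\eps)$, so both bounds hold for all time. Since $\delta_1$ is arbitrary, $\sup_\tau\|w\|_\infty\to0$ as $\hat\eps\to0$.

\emph{Step 2: it converges to a periodic one.} The difference $w(\tau+2\pi)-w(\tau)$ is a pinned solution of a homogeneous admissible equation. By Lemma \ref{pin}, the sequence $w(2\pi i)$ converges geometrically in $\cB$, uniformly in $(\nu,z)$. Each term is continuous in $(\nu,z)$, and hence so is the limit. The limit is the initial value of a periodic pinned solution, again denoted by $w$, which obeys the bounds of Step 1. It is a true solution exactly when the correction
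\[
\beta(\nu,z)=\ell w(2\pi^-)\in\R\times\R^2
\]
vanishes.

\emph{Step 3: the correction.} By Duhamel's formula,
\[
\beta=\ell U(2\pi,0)w(0)+\frac1\nu\int_0^{2\pi}\ell U(2\pi,\tau)\,[\eps g-\mathcal R_\nu]\,d\tau .
\]
We have $\ell Mw(0)=0$ and $\|w\|_\eta\le C\hat\eps$. Lemma \ref{weighted}(c) therefore gives, as $\hat\eps\to0$ and $\lambda/|\lambda|\to\mu$,
\begin{equation}\label{beta}
\frac\omega{2\pi}\,\beta=\big(\eps\Omega_\mu(z)-(\nu-\omega),\ \eps F_\mu(z)\big)+o(\hat\eps).
\end{equation}
Put $\nu=\omega+\eps s$, where $|s|\le s_0$ and $s_0>\max_{\overline\cO}|\Omega_\mu|$. The continuous map $\omega\beta/(2\pi\eps)$ converges uniformly on $[-s_0,s_0]\times\overline\cO$ to $(\Omega_\mu(z)-s,F_\mu(z))$. The limit has no zero on the boundary, and its degree is $-\deg(F_\mu,\cO,0)\neq0$. So $\beta$ has a zero, and \eqref{beta} gives the expansions in (a).

\emph{Step 4: the converse.} By \eqref{chart}, we may replace $u$ by a shift $u^q$, with $q\to0$, so that $\ell w(0)=0$. This changes $z$ by $o(1)$. Then $w$ is a pinned solution all of whose corrections vanish. Lemma \ref{pin} and periodicity give $\|w\|_\eta\le C\hat\eps$, so \eqref{beta} holds with $\beta=0$. Its first component shows that $\nu-\omega=O(\eps)$, and its second then gives $F_\mu(z_0)=0$.
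\end{proof}

\subsection{The motion of the center}

Let $z_0$ be a nondegenerate zero of $F_\mu$, and let $u_\lambda$ be given by Theorem \ref{exist} for a small disc $\cO$ around $z_0$. Then $z_\lambda\to z_0$. We also allow $\lambda=0$, in which case $u_\lambda=u_*$, $\nu_\lambda=\omega$ and $z_\lambda=0$. Let $u$ be another solution of \eqref{rd2} with $(\nu,z)=(\nu_\lambda,z_\lambda)$ and with bounded, uniformly continuous initial data. Suppose that
\begin{equation}\label{boot}
\|u-u_\lambda\|_\infty\le\delta_1\quad\text{on }[0,\tau^*].
\end{equation}
In the rest of this section, $o(1)$ denotes a quantity that is as small as we wish once $\delta_1$ and the wedge are small.

Let $\tau_i=2\pi Ji\le\tau^*$, with $J$ as in Lemma \ref{weighted}. By \eqref{chart}, there is a unique decomposition
\[
u(\tau_i)=u_\lambda^{q_i}(0)+w_i,\qquad \ell w_i=0,\qquad q_i=(s_i,y_i)\ \text{small},
\]
and $|q_i|+\|w_i\|_\eta\le C\|u(\tau_i)-u_\lambda(0)\|_\eta$. We regard $z_\lambda+y_i$ as the center of $u$. Put $\eps'=2\pi J\eps/\omega$ and $\varrho_i=\eps|y_i|+\|w_i\|_\eta$.

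\begin{lemma}\label{motion}
On $[\tau_i,\tau_{i+1}]$ we have $\|u-u_\lambda^{q_i}\|_\eta\le C\varrho_i$. If $\tau_{i+1}\le\tau^*$, then
\[
y_{i+1}=y_i+\eps'F_\mu'(z_0)y_i+o(1)\varrho_i,\qquad |s_{i+1}-s_i|\le C\varrho_i,\qquad \|w_{i+1}\|_\eta\le\tfrac12\|w_i\|_\eta+C\eps|y_i| .
\]
\end{lemma}

\begin{proof}
The shifted wave $u_\lambda^{q_i}$ solves \eqref{rd2} with $z_\lambda-y_i$ in place of $z_\lambda$. Hence $w=u-u_\lambda^{q_i}$ solves a linear equation that is $o(1)$-admissible up to time $\tau^*$, with the forcing
\[
\eps\big[g(x+z_\lambda,u_\lambda^{q_i},\lambda)-g(x+z_\lambda-y_i,u_\lambda^{q_i},\lambda)\big]=\eps\sum_j\mu_j\,y_i\cdot\nabla_xg_j(x+z_0,u_*,0)+o(1)\eps|y_i|
\]
in $\cB$. The first assertion follows from Gronwall's inequality. Parts (b) and (c) of Lemma \ref{weighted} give
\[
\|w(\tau_{i+1})\|_\eta\le\tfrac14\|w_i\|_\eta+C\eps|y_i|,\qquad \ell w(\tau_{i+1})=\eps'\big(\Omega_\mu'(z_0)y_i,\ F_\mu'(z_0)y_i\big)+o(1)\varrho_i .
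\]
By \eqref{chart}, we have $q_{i+1}-q_i=(I+o(1))\,\ell w(\tau_{i+1})$ and $\|w_{i+1}-w(\tau_{i+1})\|_\eta\le C|q_{i+1}-q_i|$. The three estimates follow.
\end{proof}

Assumption \eqref{boot} is removed as follows. Recall that $\sup_\tau\|u_\lambda-\bar u_{\nu_\lambda}\|_\infty\to0$. By Proposition \ref{confine}, for each $\delta_1$ there are $\delta_3>0$ and a wedge in which
\begin{equation}\label{close}
\|u(0)-u_\lambda(0)\|_\infty+\sup_{[0,\tau^*]}\|u-u_\lambda\|_\eta\le\delta_3\quad\Longrightarrow\quad\sup_{[0,\tau^*]}\|u-u_\lambda\|_\infty\le\delta_1/2 .
\end{equation}
By continuity, \eqref{boot} persists for as long as the left-hand inequality holds.

\subsection{The case $\lambda=0$}

\begin{thm}\label{stab0}
Assume Hypotheses \ref{h1}--\ref{h3}, and let $\lambda=0$. There are $C,\gamma>0$, and for each $\delta_1>0$ there is $\delta>0$, with the following property. Let $u_0$ be uniformly continuous, with $\mathcal E=\|u_0-u_*(\cdot,0)\|_\infty\le\delta$. Then the solution of \eqref{rd} with initial data $u_0$ is global, and there is $(s,y)$ with $|s|+|y|\le C\mathcal E$ such that, for all $x\in\R^2$ and $t\ge0$,
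\[
|u(x,t)-u_*(x,\omega t)|\le\delta_1,\qquad |u(x,t)-u_*(x-y,\omega t+s)|\le C\mathcal E\,e^{\eta|x|-\gamma t}.
\]
\end{thm}

\begin{proof}
We may assume that $\delta_1$ is small. While \eqref{boot} holds, Lemma \ref{motion} with $\eps=0$ gives $\|w_i\|_\eta+|q_{i+1}-q_i|\le C2^{-i}\mathcal E$. Thus $\|u-u_*\|_\eta\le C\mathcal E$. For small $\delta$, \eqref{close} shows that \eqref{boot} holds for all time. The $q_i$ converge geometrically, and we take $(s,y)$ to be their limit.
\end{proof}

\subsection{The case $\lambda\neq0$}

\begin{thm}\label{anchor}
Assume Hypotheses \ref{h1}--\ref{h3}. Let $\mu\in S^{n-1}$, let $z_0$ be a nondegenerate zero of $F_\mu$, and let $u_\lambda$ be the perturbed rotating wave with $z_\lambda\to z_0$ given by Theorem \ref{exist}.
\begin{enumerate}
\item[(a)] Suppose that both eigenvalues of $F_\mu'(z_0)$ have negative real part. There are $C,\gamma>0$, and for each $\delta_1>0$ there are $\delta>0$ and a wedge around $\mu$, with the following property. Let $\lambda$ lie in the wedge, and let $u_0$ be uniformly continuous, with $\mathcal E=\|u_0-u_\lambda(\cdot-z_\lambda,0)\|_\infty\le\delta$. Then the solution of \eqref{rd} with initial data $u_0$ is global, and there is $s$ with $|s|\le C\mathcal E$ such that, for all $x\in\R^2$ and $t\ge0$,
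\[
|u(x,t)-u_\lambda(x-z_\lambda,\nu_\lambda t)|\le\delta_1,\qquad |u(x,t)-u_\lambda(x-z_\lambda,\nu_\lambda t+s)|\le C\mathcal E\,e^{\eta|x|-\gamma|\lambda|t}.
\]
\item[(b)] Suppose that $F_\mu'(z_0)$ has an eigenvalue with positive real part. There are $\delta_*>0$ and a wedge around $\mu$ such that, for each $\lambda$ in the wedge, some solutions starting arbitrarily close to the periodic orbit reach distance $\delta_*$ from it. Both distances are measured in the supremum norm.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Choose a norm on $\R^2$ and $b>0$ such that $|(I+\eps'F_\mu'(z_0))y|\le(1-b\eps)|y|$ for small $\eps$. Let $\varkappa=b/(4C)$, with $C$ from Lemma \ref{motion}, and put
\[
Z_i=|y_i|+\varkappa\|w_i\|_\eta .
\]
When the $o(1)$ term in that lemma is at most $\min(b,\varkappa)/4$, we get
\[
Z_{i+1}\le Z_i-\tfrac12b\eps|y_i|-\tfrac14\varkappa\|w_i\|_\eta .
\]
Hence $Z_i\le C\mathcal E\,e^{-\gamma'\eps i}$ for some $\gamma'>0$, and $|s_{i+1}-s_i|\le C(Z_i-Z_{i+1})$. It follows that $\|u-u_\lambda\|_\eta\le C\mathcal E$ while \eqref{boot} holds, with $C$ independent of $\lambda$. For small $\delta$, \eqref{close} shows that \eqref{boot} holds for all time. The $s_i$ converge to a limit $s$, and $|s_i-s|\le CZ_i$. The first assertion of Lemma \ref{motion} now gives the decay estimate.

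(b) Split $y=y^++y^-$ along the spectral subspaces of $F_\mu'(z_0)$, where $y^+$ belongs to the eigenvalues of positive real part. The complementary subspace is trivial or is the eigenline of a negative eigenvalue. In suitable norms, $I+\eps'F_\mu'(z_0)$ expands $y^+$ by a factor of at least $1+b\eps$ and does not expand $y^-$. For small $\varkappa>0$, put
\[
Z_i=|y_i^+|-|y_i^-|-\varkappa\|w_i\|_\eta .
\]
While $Z_i>0$ we have $|y_i|+\|w_i\|_\eta\le C|y_i^+|$, and Lemma \ref{motion} gives $Z_{i+1}-Z_i\ge\varrho_i/C\ge\eps Z_i/C$.

Start from $u(0)=u_\lambda^{(0,y_0)}(0)$, with $y_0=y_0^+\ne0$ arbitrarily small. Then $Z_i$ grows geometrically, and $|s_i|\le CZ_i$. Fix $\delta_4$ small compared with $\delta_3$. Until $|y_i|$ first exceeds $\delta_4$, we have $\|u-u_\lambda\|_\eta\le C\delta_4$, so \eqref{boot} persists by \eqref{close}. Hence there is a first index $i$ with $|y_i|>\delta_4$, and $\|u(\tau_i)-u_\lambda(0)\|_\eta\le C\delta_4$ at this index.

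For small $s$, \eqref{chart} gives $|\ell(u(\tau_i)-u_\lambda(s))|\ge|y_i|/C$. For $s$ away from $2\pi\mathbb Z$, the distance $\|u_\lambda(s)-u_\lambda(0)\|_\eta$ is bounded below, because $W$ has minimal period $2\pi$. So $u(\tau_i)$ is at distance at least $\delta_4/C$ from the orbit in $\cB$, and therefore also in the supremum norm.
\end{proof}

\section{Examples}

We first record how the drift field transforms under rotations. The substitution $w(x,\tau)\mapsto w(e^{-\ii\theta}x,\tau+\theta)$ fixes $u_*$ and commutes with the operator in \eqref{fred}. It takes $y\cdot\nabla u_*$ to $(e^{\ii\theta}y)\cdot\nabla u_*$. Consequently,
\begin{equation}\label{rot}
\langle h\rangle=(s,y)\quad\Longrightarrow\quad\big\langle h(e^{-\ii\theta}x,\tau+\theta)\big\rangle=(s,e^{\ii\theta}y).
\end{equation}

\subsection{Circularly symmetric inhomogeneities}

Suppose, as in \cite{BLM}, that each $g_j(\cdot,u,0)$ is circularly symmetric about a point $\xi_j$. By \eqref{rot}, $F_j(\xi_j+e^{\ii\theta}z)=e^{\ii\theta}F_j(\xi_j+z)$. So $F_j(\xi_j)=0$, and $F_j'(\xi_j)$ is multiplication by a complex number $\alpha_j$. Theorems \ref{exist} and \ref{anchor}, applied with $\mu=\pm e_j$, give the following.

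\begin{cor}\label{wedge}
Assume Hypotheses \ref{h1}--\ref{h3}, and let $\alpha_j\ne0$. There is $\eps_0>0$ such that \eqref{rd} has a perturbed rotating wave centered near $\xi_j$ whenever $0<|\lambda_j|<\eps_0$ and $|\lambda_l|<\eps_0|\lambda_j|$ for all $l\ne j$. It is stable in the sense of Theorem \ref{anchor}(a) if $\lambda_j\real\alpha_j<0$, and unstable if $\lambda_j\real\alpha_j>0$.
\end{cor}

For $\mu$ near the axis, the limiting center is
\[
\xi_j-\alpha_j^{-1}\sum_{l\ne j}\frac{\mu_l}{\mu_j}F_l(\xi_j)+O\Big(\sum_{l\neq j}\mu_l^2\Big),
\]
which in general differs from $\xi_j$. Anchoring continues away from the axis for as long as this zero of $F_\mu$ remains a hyperbolic sink.

\subsection{Beyond the wedges}

Suppose that every $F_j$ points strictly inward along the boundary of one disc. Then $F_\mu$ has degree $1$ on that disc whenever all $\mu_j\ge0$. This set of directions is compact. Theorem \ref{exist} therefore gives a perturbed rotating wave for every small $\lambda\neq0$ in the closed positive orthant, with no nondegeneracy assumption.

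For broad inhomogeneities the anchors can be located explicitly. Let $g_j=H_j(x/L)\,G(u)$, where the $H_j$ are scalar Schwartz functions and $L$ is large, and put $H=\sum_j\mu_jH_j$. By \eqref{rot}, the planar component of $\langle G(u_*)\rangle$ vanishes, and that of $\langle(y\cdot x)G(u_*)\rangle$ equals $\alpha y$ for some $\alpha\in\mathbb C$. Taylor's formula in $\cB$ gives
\[
LF_\mu(Lz)\to\alpha\nabla H(z)\quad\text{in }C^1\text{ as }L\to\infty .
\]
The Jacobian of the limit has trace $\real\alpha\,\Delta H$ and determinant $|\alpha|^2\det\nabla^2H$. Suppose that $\real\alpha>0$. For large $L$, each nondegenerate local maximum of $H$ then yields an anchored wave, while nondegenerate minima and saddles yield unstable waves. If $\real\alpha<0$, maxima and minima exchange roles. For example, if $\real\alpha>0$, then $n$ well separated Gaussians with equal positive amplitudes give $n$ coexisting anchors, in a direction far from every axis.

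\subsection{Limitations}

Hypotheses \ref{h1}--\ref{h3} are the usual spectral stability conditions. There is numerical support for them in standard models \cite{B1,SS}, but we do not verify them for a particular system. Unlike \cite{BLM}, we do not allow the inhomogeneities to act on the diffusion matrix.

The basin in Theorem \ref{anchor}(a) contains the retuned spirals $\bar u_{\nu_\lambda}(\cdot-z,0)$ for $z$ near $z_0$. We have not shown that the untuned spiral $u_*(\cdot-z,0)$ is captured when $\nu_\lambda\ne\omega$. In that case two different wave numbers meet in the far field and the phase $\psi$ is unbounded, which Lemma \ref{phase} does not cover.

\end{document}
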